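\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\card}{card}

\begin{document}
\title[Quartic and cubic Weyl sums]{Quartic and cubic Weyl sums:\\ beyond Weyl's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We improve the exponent $7/8$ in Weyl's inequality for quartic exponential sums. For the sum over fourth powers, a power is saved throughout the minor arcs. The sum over the first $P$ cubes is shown to be $o(P^{3/4})$ on the minor arcs, with a saving larger than any power of $\log P$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the size of the Weyl sums
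$$S(\varphi)=\sum_{1\le x\le P}e(\varphi(x))\quad\text{and}\quad f_k(\alpha)=\sum_{1\le x\le P}e(\alpha x^k),$$
where $\varphi$ is a real polynomial of degree $k$ with leading coefficient $\alpha$. Suppose that $a\in\mathbb Z$ and $q\in\mathbb N$ satisfy
\begin{equation}\label{1.1}
(a,q)=1\quad\text{and}\quad|\alpha-a/q|\le q^{-2}.
\end{equation}
The method introduced by Weyl \cite{Weyl} in 1916 gives
\begin{equation}\label{1.2}
S(\varphi)\ll P^{1+\eps}(q^{-1}+P^{-1}+qP^{-k})^{2^{1-k}}
\end{equation}
(see \cite[Lemma 2.4]{hlm}). However favourable the size of $q$, this is no better than $P^{3/4+\eps}$ for $k=3$, and $P^{7/8+\eps}$ for $k=4$. Our limited knowledge of these sums is the main obstacle in applications of the circle method to diagonal equations of low degree. The work of Br\"udern and Wooley \cite{BW} on pairs of quartic forms, which rests on the distribution of the large values of $f_4$, is a good example, and it prompted the present investigation.

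For $k\ge6$, the exponent in \eqref{1.2} has been superseded through Vinogradov's mean value theorem \cite{BDG,Woo19}. The exponents $3/4$ and $7/8$, by contrast, have not been improved in general (see the accounts in \cite{HB4,FG,Hu}). Heath-Brown \cite{HB4} showed that $f_4(\alpha)\ll_\alpha P^{5/6+\eps}$ when $\alpha$ is a quadratic irrational, using the fact that such numbers have good approximations with smooth denominators. For other algebraic irrationals the exponent has remained $7/8$. Our main result lowers it with no condition beyond one on the size of $q$.

\begin{theorem}\label{thm1.1}
Let $\varphi$ be a real quartic polynomial whose leading coefficient $\alpha$ satisfies \eqref{1.1} with $P^{3/2}\le q\le P^{5/2}$. Then
$$S(\varphi)\ll P^{7/8+\eps}\bigl(P^{3/2}q^{-1}+P^{-7/16}+qP^{-5/2}\bigr)^{1/112}.$$
\end{theorem}

In particular, one has $S(\varphi)\ll P^{7/8-1/256+\eps}$ when $P^{31/16}\le q\le P^{33/16}$. By Roth's theorem this bound holds, with a constant depending on $\alpha$, whenever $\alpha$ is an algebraic irrational.

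Less was known about cubes. Vaughan \cite{V86} replaced the factor $P^\eps$ in the minor arc bound for $f_3$ by a power of $\log P$. Heath-Brown \cite{HB3} obtained the exponent $5/7$ for quadratic irrationals, assuming the $abc$-conjecture. Kerr \cite{Kerr} and Hu \cite{Hu} improve \eqref{1.2} for rational $\alpha$ when $q>P^2$, but their bounds are no smaller than $P^{3/4}$. We pass below $P^{3/4}$, although not by a power of $P$.

\begin{theorem}\label{thm1.2}
Suppose that \eqref{1.1} holds with $P^{7/5}\le q\le P^{8/5}$. Then, uniformly for real $\gamma$, one has
$$\sum_{1\le x\le P}e(\alpha x^3+\gamma x)\ll P^{3/4}\exp\bigl(-\sqrt{\log P}\bigr).$$
\end{theorem}

For monomials, the denominators omitted from these theorems can be treated by classical means.

\begin{theorem}\label{thm1.3}
Whenever \eqref{1.1} holds, one has
\begin{align*}
f_4(\alpha)&\ll P(q^{-1}+qP^{-4})^{1/4}+P^{7/8-1/456+\eps},\\
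f_3(\alpha)&\ll P(q^{-1}+qP^{-3})^{1/3}+P^{3/4}\exp\bigl(-\sqrt{\log P}\bigr).
\end{align*}
\end{theorem}

The first terms are negligible when $P\le q\le P^{k-1}$, so Weyl's bound is improved on the whole of the classical minor arcs. As an application we sharpen a theorem of Danicic \cite{Dan} from 1957, which gave the next result with exponent $-1/8+\eps$ (see \cite{Bak16} for the history).

\begin{theorem}\label{thm1.4}
Uniformly for real $\alpha$, one has
$$\min_{1\le x\le P}\|\alpha x^4\|\ll P^{-1/8-1/456+\eps}.$$
\end{theorem}

We now outline the proofs. Differencing a cubic sum produces quadratic sums, and these are typically of size $P^{1/2}$. Any progress therefore requires cancellation between them. In \S2 we difference by multiples $mh$ of an integer $m$. This device is familiar from the $q$-analogue of van der Corput's method \cite{HB3,HB4}, where $m$ divides $q$. Here $m$ is unrelated to $\alpha$, and we average over it before taking absolute values. The task becomes that of estimating sums such as
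\begin{equation}\label{1.3}
\sum_m e(\gamma m^3)\sum_x e(m\theta x^2),
\end{equation}
in which the set of multipliers $m$ is at our disposal.

For quartic sums we take the primes $p$ of size $P^{1/16}$. A single approximation $b/r$ to $\theta$ serves for all of them, and Poisson summation turns \eqref{1.3} into a short sum with phase $-\overline{bp}\,l^2/r$. Because a quartic has to be differenced twice, the number $\theta$ takes nearly $P^2$ values, and the fractions $b/r$ that occur form a sizeable part of all fractions of their height. We may then afford to apply H\"older's inequality with a large exponent and sum over all $b$ and $r$. This is carried out in \S\S3 and 4. The combination of Poisson summation with high moments is in the spirit of Bombieri and Iwaniec \cite{BI}, and the congruence that arises is treated by clearing denominators, as in Karatsuba's work on short Kloosterman sums \cite{Kar}.

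For cubic sums there are too few values of $\theta$, and we argue differently. We let $m$ run over divisors of a number $W$ with many prime factors. By the modularity of the theta function, the inner sums in \eqref{1.3}, taken together, follow one of little more than $W$ patterns (\S6). The factors $e(\gamma m^3)$ correlate with any one pattern for a proportion of the differences $h$ substantially smaller than $1/W$ (\S5). Cancellation follows. This comparison is a finite relative of the entropy arguments used for multiplicative actions in ergodic theory \cite{Rud}. The points at which we evaluate the theta function were studied by Marklof and Str\"ombergsson \cite{MS}, and recently on congruence covers in \cite{PC}, but we need no equidistribution theorem for them. The arguments for the two degrees share only \S2 and the final deductions in \S9.

\emph{Notation}. We assume throughout that $P$ is large. Statements involving $\eps$ hold for every $\eps>0$, and implicit constants depend at most on $\eps$ unless otherwise indicated. We write $e(z)=e^{2\pi iz}$, and $\|\theta\|$ for the distance from $\theta$ to the nearest integer. A bar over an integer denotes its inverse modulo $r$. The bound $\tau(n)\ll n^\eps$ for the divisor function is used freely.

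\section{Differencing in progressions}
We begin by recalling some standard consequences of \eqref{1.1}. One has
\begin{equation}\label{2.1}
\|\alpha v\|\ge 1/(2q)\qquad(1\le v\le q/2).
\end{equation}
On dividing the range for $v$ into blocks of length $q/2$, it follows that for $V,N\ge1$, $\Delta>0$ and real $\beta$,
\begin{align}
\card\{1\le v\le V:\|\alpha v+\beta\|\le\Delta\}&\ll(V/q+1)(q\Delta+1),\label{2.2}\\
\sum_{1\le v\le V}\min\{N,\|\alpha v\|^{-1}\}&\ll(V/q+1)(N+q\log 2q).\label{2.3}
\end{align}

The next lemma is a smoothed form of van der Corput's inequality. It is important that no absolute values occur in the definition of $D$.

\begin{lemma}\label{lem2.1}
Let $\psi$ be a real cubic polynomial with leading coefficient $\lambda$, let $I\subseteq[1,P]$ be an interval, and let $P\le N\le2P$. There is a real number $\beta$ with the following property. Whenever $m\in\mathbb N$ and $1\le H\le P/(2m)$, the sum
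$$D=\sum_{h\in\mathbb Z}e^{-\pi h^2/H^2}e(2\lambda m^3h^3+2\beta mh)\sum_{x\in\mathbb Z}e^{-\pi x^2/N^2}e(2mh\psi'(x))$$
is real and non-negative, and
$$\Bigl|\sum_{x\in I}e(\psi(x))\Bigr|^2\ll PH^{-1}(\log P)^2D.$$
\end{lemma}

\begin{proof}
Put $G(\xi)=\sum_{x\in\mathbb Z}e^{-\pi x^2/(2N^2)}e(\psi(x)+\xi x)$. By orthogonality,
$$\sum_{x\in I}e(\psi(x))=\int_0^1G(\xi)\sum_{x\in I}e^{\pi x^2/(2N^2)}e(-\xi x)\d\xi.$$
The inner sum is $O(\min\{P,\|\xi\|^{-1}\})$, by partial summation. We apply Schwarz's inequality and divide the range of integration into intervals of length at most $1/P$. This gives
\begin{equation}\label{2.4}
\Bigl|\sum_{x\in I}e(\psi(x))\Bigr|^2\ll P(\log P)^2\int_{-1/P}^{1/P}|G(\beta+\xi)|^2\d\xi,
\end{equation}
where $\beta$ is chosen to maximise the integral.

Since $\psi(x+y)-\psi(x-y)=2y\psi'(x)+2\lambda y^3$, for every integer $y$ we have
$$\int_0^1|G(\beta+\xi)|^2e(-2y\xi)\d\xi=\sum_{x\in\mathbb Z}e^{-\pi(x^2+y^2)/N^2}e(2y\psi'(x)+2\lambda y^3+2\beta y).$$
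Define $K>0$ by $K^{-2}=H^{-2}-m^2N^{-2}$, so that $H\le K\le2H$. Take $y=mh$, multiply by $e^{-\pi h^2/K^2}$ and sum over $h$. By Poisson summation,
$$D=K\int_{-1/2}^{1/2}|G(\beta+\xi)|^2\sum_{j\in\mathbb Z}e^{-\pi K^2(2m\xi-j)^2}\d\xi.$$
All terms are non-negative, and the exponential with $j=0$ is $\gg1$ for $|\xi|\le1/P$. The lemma now follows from \eqref{2.4}.
\end{proof}

The terms of $D$ with $h=0$ or $|h|>H\log P$ contribute $O(P)$, and those indexed by $h$ and $-h$ are complex conjugates. In applications we therefore need only consider $1\le h\le H\log P$.

\section{A mean value estimate}
In this section and the next we put
\begin{equation}\label{3.1}
M=P^{1/16},\qquad J=M^{1/2},\qquad L=J\log P,\qquad Q=PJ=M^{33/2},
\end{equation}
and write $\mathscr P$ for the set of primes in $(M/2,M]$. For $\boldsymbol\xi\in\mathbb R^3$, let
$$e_{\boldsymbol\xi}(p,l)=e(\xi_1l+\xi_2p+\xi_3p^3).$$

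\begin{lemma}\label{lem3.1}
Let $|\nu|\le1/2$, and let $\mathscr L$ be the set of pairs $(p,l)\in\mathscr P\times\mathbb Z$ with $l\ne0$ and $|l-p\nu|\le L$. For $1\le r\le Q$, let $c_r(p,l)$ be complex numbers of modulus at most $1$. Then
$$\sum_{r\le Q}\sum_{b=1}^r\sup_{\boldsymbol\xi}\Bigl|\sum_{\substack{(p,l)\in\mathscr L\\ p\nmid r}}c_r(p,l)e(b\bar pl^2/r)e_{\boldsymbol\xi}(p,l)\Bigr|^{28}\ll P^\eps Q^2M^{51/2}.$$
\end{lemma}

\begin{proof}
Denote the inner sum by $V(\boldsymbol\xi)$. Then $V^{14}$ is a trigonometric polynomial with $O(M^4L)$ frequencies, because $l_1+\dots+l_{14}$ takes $O(L)$ values once $p_1+\dots+p_{14}$ is fixed. By Cauchy's inequality and Parseval's identity,
$$\sup_{\boldsymbol\xi}|V(\boldsymbol\xi)|^{28}\ll M^4L\int_{[0,1]^3}|V(\boldsymbol\xi)|^{28}\d\boldsymbol\xi.$$
Let $s_i=1$ for $1\le i\le14$ and $s_i=-1$ for $15\le i\le28$. Consider the tuples of $28$ pairs $(p_i,l_i)\in\mathscr L$ satisfying
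\begin{equation}\label{3.2}
\sum_is_il_i=\sum_is_ip_i=\sum_is_ip_i^3=0,
\end{equation}
and associate with each the integer
$$\Delta=p_1\cdots p_{28}\sum_is_il_i^2/p_i.$$
By orthogonality in $\boldsymbol\xi$ and $b$, the expression to be estimated is
\begin{equation}\label{3.3}
\ll M^4L\sum_{\mathbf p,\mathbf l}\ \sum_{\substack{r\le Q\\ r\mid\Delta}}r\ll M^4L(Q^2N_0+P^\eps QN_1),
\end{equation}
where $N_0$ and $N_1$ count these tuples with $\Delta=0$ and $\Delta\ne0$, respectively.

Hua's estimate (see \cite[equation (1.1)]{Woo15}) states that
$$\int_0^1\!\!\int_0^1\Bigl|\sum_{1\le x\le M}e(\xi x^3+\xi'x)\Bigr|^{10}\d\xi\d\xi'\ll M^{6+\eps}.$$
The last two equations in \eqref{3.2} thus have $O(M^{24+\eps})$ solutions $\mathbf p$, and the first then has $O(L^{27})$ solutions $\mathbf l$. Hence $N_1\ll P^\eps M^{75/2}=P^\eps QM^{21}$.

Now suppose that $\Delta=0$, and partition the indices according to the value of $p_i$. There are $O(1)$ possible partitions. If a block consists of $g$ indices with $p_i=p$, then the sum of $s_il_i^2$ over this block is divisible by $p$. Since $0<|l_i|\le p/2+L<p$, we must have $g\ge2$. Moreover, when $p$ and all but one of these $l_i$ are given, there are at most two choices for the last. The block therefore admits $O(ML^{g-1})$ choices, and $ML^{g-1}\le(ML)^{g/2}$. It follows that $N_0\ll(ML)^{14}\ll P^\eps M^{21}$. Substitution into \eqref{3.3} completes the proof.
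\end{proof}

\section{Averages of quadratic Weyl sums}
We retain the notation \eqref{3.1}, and define
\begin{align*}
\Psi(\theta,\theta')&=\sum_{x\in\mathbb Z}e^{-\pi x^2/P^2}e(\theta x^2+\theta'x),\\
U(\theta)&=\sup_{\theta',\gamma,\gamma'\in\mathbb R}\Bigl|\sum_{p\in\mathscr P}\Psi(p\theta,p\theta')e(\gamma p^3+\gamma'p)\Bigr|.
\end{align*}
Without cancellation over $p$, the typical size of $U(\theta)$ would be about $P^{1/2}M$. Our aim is to save $M^{1/4}$ on average over the multiples of $\alpha$. We first describe the dependence on $p$ of the Gauss sums that occur. Write
$$G(r;b,c)=\sum_{x=1}^re\bigl((bx^2+cx)/r\bigr).$$

\begin{lemma}\label{lem4.1}
Let $(b,r)=1$ and $c\in\mathbb Z$. There are real numbers $\rho,\eta_1,\eta_2$, with $0\le\rho\le\sqrt{2r}$, such that for all primes $p\nmid2r$ and all integers $l$ one has
$$G(r;pb,pc+2l)=\rho\chi_r(p)e\bigl(-\overline{bp}\,l^2/r+\eta_1l+\eta_2p\bigr).$$
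Here $\chi_r(p)=\pm1$ depends only on $r$ and $p$.
\end{lemma}

\begin{proof}
The substitution $x\mapsto x-\overline{bp}\,l$ gives
$$G(r;pb,pc+2l)=e\bigl(-(\overline{bp}\,l^2+\bar bcl)/r\bigr)G(r;pb,pc).$$
By the classical evaluation of quadratic Gauss sums, $G(r;b,c)$ is either zero or of the shape $\sqrt{(2,r)r}\,e(\eta_2)$ with $8r\eta_2\in\mathbb Z$. The square root lies in the field generated by $e(1/(8r))$. The automorphism $e(1/(8r))\mapsto e(p/(8r))$ multiplies it by a sign $\chi_r(p)$, sends $e(\eta_2)$ to $e(\eta_2p)$, and sends $G(r;b,c)$ to $G(r;pb,pc)$.
\end{proof}

Next we introduce the weights produced by Poisson summation. Let $\mathscr B$ be the rectangle of points $(\omega,\nu)$ with $|\omega|\le1$ and $|\nu|\le1/2$. For $r\le Q$, $p\in\mathscr P$ and $l\in\mathbb Z$, put
$$\sigma=Q/r,\qquad\zeta=1-2i\sigma\omega p/M,\qquad y=(l-p\nu)/J,$$
and
$$w_r(p,l;\omega,\nu)=\zeta^{-1/2}\exp(-4\pi\sigma^2y^2/\zeta).$$
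Since $\sigma\ge1$, we have $\mathrm{Re}(\sigma^2/\zeta)\ge\sigma^2/(1+4\sigma^2)\ge1/5$, and so $|w_r|\le e^{-2y^2}$. Also $|\zeta|\ge1$, $\partial_\omega\zeta\ll\sigma$ and $\partial_\nu y\ll J$. On differentiating, we find that
\begin{equation}\label{4.1}
\partial_\omega^i\partial_\nu^jw_r\ll\sigma^{3i}(\sigma^2J)^je^{-y^2}\qquad(i,j\in\{0,1\})
\end{equation}
throughout $\mathscr B$. For $(b,r)=1$, define
\begin{equation}\label{4.2}
F(r,b)=\sup_{(\omega,\nu)\in\mathscr B}\,\sup_{\boldsymbol\xi}\Bigl|\sum_{\substack{p\in\mathscr P\\p\nmid r}}\sum_{l\ne0}\chi_r(p)w_r(p,l;\omega,\nu)e(-\overline{bp}\,l^2/r)e_{\boldsymbol\xi}(p,l)\Bigr|.
\end{equation}

\begin{lemma}\label{lem4.2}
If $r\le Q$, $(b,r)=1$ and $|r\theta-b|\le1/Q$, then
$$U(\theta)\ll Pr^{-1/2}(M+F(r,b)).$$
\end{lemma}

\begin{proof}
Write $\theta=b/r+\omega/(rQ)$, so that $|\omega|\le1$. Since $Q^2=P^2M$, we have
$$e^{-\pi x^2/P^2}e(p\theta x^2)=e^{-\pi\zeta x^2/P^2}e(pbx^2/r).$$
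Poisson summation in each residue class modulo $r$ now yields
$$\Psi(p\theta,p\theta')=\frac{P}{r\zeta^{1/2}}\sum_{j\in\mathbb Z}G(r;pb,j)\exp\bigl(-\pi P^2(j/r-p\theta')^2/\zeta\bigr).$$
Let $c_0=\lfloor r\theta'\rfloor$. As $p$ is odd, each integer $j$ is uniquely of the form $pc+2l$ with $c\in\{c_0,c_0+1\}$ and $l\in\mathbb Z$. Put $\nu_c=(r\theta'-c)/2$. Then $|\nu_c|\le1/2$ and $j/r-p\theta'=2(l-p\nu_c)/r$, whence
$$\Psi(p\theta,p\theta')=\frac Pr\sum_{c=c_0}^{c_0+1}\sum_{l\in\mathbb Z}G(r;pb,pc+2l)w_r(p,l;\omega,\nu_c).$$
Note that $c_0$, $\nu_c$ and $\omega$ are independent of $p$.

We insert this formula into the definition of $U(\theta)$. Only $O(1)$ primes in $\mathscr P$ divide $r$. For these, squaring out shows that $|G(r;pb,j)|^2\le r(2pb,r)\le2Mr$, while $\sum_l|w_r|\ll J$. They therefore contribute $O(Pr^{-1/2}M)$. For the other primes we apply Lemma \ref{lem4.1}. The terms with $l=0$ contribute $O(Pr^{-1/2}M)$, and the rest contribute $O(Pr^{-1/2}F(r,b))$.
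\end{proof}

\begin{lemma}\label{lem4.3}
For $B\ge1$, one has
$$\sum_{Q/(2B)<r\le Q/B}\ \sum_{\substack{b=1\\(b,r)=1}}^rF(r,b)^{28}\ll P^\eps B^5Q^2M^{26}.$$
\end{lemma}

\begin{proof}
Let $\Phi$ be the sum inside the absolute value in \eqref{4.2}. On an interval of length $\ell$, a smooth function $g$ satisfies $\sup|g|\le\ell^{-1}\int(|g|+\ell|g'|)$. We use this in both $\omega$ and $\nu$, on subrectangles of $\mathscr B$ with sides $\ell_1=B^{-3}$ and $\ell_2=(B^2J)^{-1}$. By H\"older's inequality,
$$F(r,b)^{28}\ll B^5J\sum_{i,j\in\{0,1\}}\iint_{\mathscr B}\sup_{\boldsymbol\xi}\bigl|\ell_1^i\ell_2^j\partial_\omega^i\partial_\nu^j\Phi\bigr|^{28}\d\omega\d\nu.$$
Fix $i,j,\omega,\nu$. By \eqref{4.1}, the coefficients $\chi_r(p)\ell_1^i\ell_2^j\partial_\omega^i\partial_\nu^jw_r$ are $O(e^{-y^2})$, and they do not depend on $b$. The terms with $|l-p\nu|>L$ contribute $O(1)$ inside the absolute value. Since $b\mapsto-\bar b$ permutes the reduced residues, Lemma \ref{lem3.1} applies to what remains. We obtain the bound $P^\eps B^5JQ^2M^{51/2}$, as required.
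\end{proof}

\begin{theorem}\label{thm4.4}
Suppose that \eqref{1.1} holds with $P^{3/2}\le q\le P^{5/2}$. Put $X=12P^2M^{-1}\log P$ and $E=1+X/q+q/Q^2$. Then
$$\sum_{1\le n\le X}U(\alpha n)\ll P^{1/2+\eps}XM^{3/4}E^{1/28}.$$
\end{theorem}

\begin{proof}
By Dirichlet's theorem, for each $n$ there are coprime integers $b_n,r_n$ with $1\le r_n\le Q$ and $|r_n\alpha n-b_n|\le1/Q$. Let $1\le B\le M$. If $r_n\le Q/B$, then $n$ divides an integer $v\le XQ/B$ with $\|\alpha v\|\le1/Q$. Since $Q\le q\le XQ/M$, it follows from \eqref{2.2} that
\begin{equation}\label{4.3}
\card\{n\le X:r_n\le Q/B\}\ll P^\eps X/B.
\end{equation}
Let $\mathscr N_B$ be the set of $n\le X$ with $Q/(2B)<r_n\le Q/B$. For these $n$ one has $|\alpha n-b_n/r_n|\le2B/Q^2$. By \eqref{2.2} again, the number of $n\in\mathscr N_B$ for which $b_n/r_n$ has a given value modulo $1$ is
$$\ll(X/q+1)(qB/Q^2+1)\ll BE.$$
We now apply H\"older's inequality, \eqref{4.3} and Lemma \ref{lem4.3}. As $Q^2\le XM^2$, we obtain
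\begin{align*}
\sum_{n\in\mathscr N_B}F(r_n,b_n)&\ll P^\eps(X/B)^{27/28}(B^6EQ^2M^{26})^{1/28}\\
&\ll P^\eps XME^{1/28}B^{-3/4}.
\end{align*}
For $n\in\mathscr N_B$ one has $Pr_n^{-1/2}\ll B^{1/2}P^{1/2}M^{-1/4}$. Thus Lemma \ref{lem4.2} and \eqref{4.3} give
$$\sum_{n\in\mathscr N_B}U(\alpha n)\ll P^{1/2+\eps}XM^{3/4}E^{1/28}B^{-1/4}.$$
Summing over powers of two $B\le M$ accounts for all $n$ with $r_n>Q/M$.

The remaining $n$ are few enough for Weyl's method. Squaring out and applying partial summation, one finds that
$$|\Psi(\theta,\theta')|^2\ll P+\sum_{1\le j\le P\log P}\min\{P,\|2\theta j\|^{-1}\}.$$
By Cauchy's inequality and \eqref{2.3}, applied with $v=2pnj$, we deduce that
$$\sum_{n\le X}U(\alpha n)^2\ll P^\eps M(MXP+P^3)\ll P^{1+\eps}M^2X.$$
By \eqref{4.3} and Cauchy's inequality once more, the $n$ with $r_n\le Q/M$ contribute $O(P^{1/2+\eps}XM^{1/2})$, which is acceptable.
\end{proof}

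\section{Cubes of divisors}
We turn to the preparations for Theorem \ref{thm1.2}. In this section and the next, we suppose that \eqref{1.1} holds with $P^{7/5}\le q\le P^{8/5}$.

Let $R=10^{-3}\log P$, let $\mathscr R$ be the set of primes in $(R/2,R]$, and put
$$n=\card\mathscr R,\qquad Y=R^n,\qquad\kappa=\lfloor R^{11/20}\rfloor,\qquad\mu=\lfloor R^{2/5}\rfloor.$$
Choose disjoint sets $\mathscr Q_1,\dots,\mathscr Q_{3\kappa}$, each consisting of $\mu$ odd primes not exceeding $R/2$. Let $W$ be the product of all the primes in $\mathscr R$ and in the $\mathscr Q_i$. Our set of multipliers is the set $\mathscr M$ of integers
\begin{equation}\label{5.1}
m=W/(g\pi_1\cdots\pi_{3\kappa}),
\end{equation}
where $g$ is a product of $\kappa$ distinct primes from $\mathscr R$, and $\pi_i\in\mathscr Q_i$. When $m$ is chosen uniformly from $\mathscr M$, the factors $g,\pi_1,\dots,\pi_{3\kappa}$ are independent and uniformly distributed. The prime number theorem shows that
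\begin{equation}\label{5.2}
Y=P^{1/2000+o(1)},\quad W=Y^{1+o(1)},\quad e^n=Y^{o(1)},\quad|\mathscr M|\le R^{4\kappa}=Y^{o(1)}.
\end{equation}
Finally, put
$$H=P/(2W),\qquad Z=H\log P,\qquad t=\lceil20n/\kappa\rceil.$$

Given $(m_1,\dots,m_t)\in\mathscr M^t$, write $g_s$ for the factor $g$ associated with $m_s$ in \eqref{5.1}. We call the tuple \emph{good} if $g_1\cdots g_t$ has at least $9n/10$ distinct prime factors.

\begin{lemma}\label{lem5.1}
Choose $(m_1,\dots,m_t)$ uniformly from $\mathscr M^t$. The probability that it is not good is at most $e^{-\kappa t/20}$. Uniformly for $u\in\mathbb Z$, the probability that it is good and satisfies $m_1^3+\dots+m_t^3=u$ is at most $Y^{-27/25+o(1)}$.
\end{lemma}

\begin{proof}
If the tuple is not good, then all $g_s$ are composed of primes from some subset of $\mathscr R$ with at most $9n/10$ elements. This has probability at most $2^n(9/10)^{\kappa t}\le e^{-\kappa t/20}$.

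For the second claim, fix $g_1,\dots,g_t$ so that the tuple is good. Let $d_s$ be the product of the primes that divide $g_s$ but not $g_1\cdots g_{s-1}$, and let $j_s\le\kappa$ be their number. Then $j_1+\dots+j_t\ge9n/10$. Since $d_s\mid m_i$ for $i<s$, the equation implies that
\begin{equation}\label{5.3}
m_s^3\equiv u-\sum_{i>s}m_i^3\pmod{d_s^3}\qquad(1\le s\le t).
\end{equation}
Suppose that $m_{s+1},\dots,m_t$ are given, together with the factors $\pi_i$ belonging to $m_s$ with $i>3j_s$. Let $\Pi$ be the product of the other $3j_s$ factors. Then $m_s\Pi$ is a given integer coprime to $d_s$, and so \eqref{5.3} confines $\Pi$ to at most $3^{j_s}$ residue classes modulo $d_s^3$. But $\Pi\le(R/2)^{3j_s}\le d_s^3$. Thus at most $3^{j_s}$ of the $\mu^{3j_s}$ values of $\Pi$ are possible. Taking $s=t,t-1,\dots,1$ in turn, we see that the probability in question is at most $(3\mu^{-3})^{9n/10}=Y^{-27/25+o(1)}$.
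\end{proof}

\begin{lemma}\label{lem5.2}
For $m\in\mathscr M$, let $\beta_m$ be real and $c_m$ complex, with $|c_m|\le1$. Put
$$C(h)=|\mathscr M|^{-1}\sum_{m\in\mathscr M}c_me(2\alpha m^3h^3+\beta_mh).$$
Then $|C(h)|\le2e^{-\kappa/20}$ for all but $O(ZY^{-21/20})$ integers $h\in[1,Z]$.
\end{lemma}

\begin{proof}
Expand $C(h)^t$, and let $C^*(h)$ be the contribution of the good tuples. By Lemma \ref{lem5.1}, if $|C(h)|>2e^{-\kappa/20}$, then $|C^*(h)|>e^{-\kappa t/20}=Y^{-o(1)}$.

Now expand $\sum_{h\le Z}|C^*(h)|^2$. By the same lemma, the pairs of tuples with equal sums of cubes contribute at most $ZY^{-27/25+o(1)}$. Every other pair gives rise to a sum
$$\Sigma=\sum_{1\le h\le Z}e(2\alpha vh^3+\beta h),$$
with $\beta$ real and $1\le|v|\le tW^3\le P^{1/100}$. Since $Z\le q\le Z^2$, two Weyl differencing steps and \eqref{2.3} show that
$$|\Sigma|^4\ll Z^3+Z\sum_{1\le h_1,h_2\le Z}\min\{Z,\|12\alpha vh_1h_2\|^{-1}\}\ll|v|Z^{3+\eps}.$$
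Hence $\Sigma\ll ZP^{-1/5}$. The coefficients of these sums have total modulus at most $1$, so by \eqref{5.2} we have $\sum_{h\le Z}|C^*(h)|^2\ll ZY^{-27/25+o(1)}$. The lemma follows.
\end{proof}

\section{The theta function}
For $z$ in the upper half-plane, define
$$\vartheta(z)=\sum_{x\in\mathbb Z}e(x^2z),\qquad\Theta(z)=(\mathrm{Im}\,z)^{1/4}\vartheta(z),\qquad\hgt(z)=\max_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\mathrm{Im}\,\gamma z.$$
We use two classical facts (see \cite{Shi}). If $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(c,d)$, with $4\mid c$ and $d\equiv1\pmod4$, then
\begin{equation}\label{6.1}
\vartheta(\gamma z)=\Bigl(\frac cd\Bigr)(cz+d)^{1/2}\vartheta(z).
\end{equation}
Here $(\frac cd)$ is the Jacobi symbol $(\frac{c}{|d|})$, with the sign reversed when $c$ and $d$ are both negative. Also, since $\vartheta$ is a modular form of weight $1/2$ for $\Gamma_0(4)$, holomorphic at the cusps, one has
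\begin{equation}\label{6.2}
\Theta(z)\ll\hgt(z)^{1/4}.
\end{equation}

There is a number $W_0$ such that $\mathscr M'=\mathscr M\cap(W_0/2,W_0]$ has $\gg|\mathscr M|/\log P$ elements. We fix such a number, and show that the vector of values $\Theta(mz)$, with $m\in\mathscr M'$, has few possible shapes.

\begin{lemma}\label{lem6.1}
Let $T\ge1$. The set of $z$ with $\hgt(mz)\le T$ for all $m\in\mathscr M'$ can be partitioned into at most $Y^{1+o(1)}T^5$ classes with the following property. If $z$ and $z'$ are in the same class, then there is a complex number $\eta$ of modulus $1$ such that
$$\Theta(mz)=\eta\Theta(mz')+O(1/T)\qquad(m\in\mathscr M').$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group of $\gamma\in\mathrm{SL}_2(\mathbb Z)$ whose bottom row $(c,d)$ has $4W\mid c$ and $d$ a square modulo $4W$. For $m\mid W$, let $\gamma_m$ be obtained from $\gamma$ by multiplying the upper right entry by $m$ and dividing the lower left entry by $m$. Then $m(\gamma z)=\gamma_m(mz)$. Since $d\equiv1\pmod4$, quadratic reciprocity gives $(\frac{m}{|d|})=(\frac dm)=1$. It therefore follows from \eqref{6.1} that
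\begin{equation}\label{6.3}
\Theta(m(\gamma z))=\Bigl(\frac cd\Bigr)\frac{(cz+d)^{1/2}}{|cz+d|^{1/2}}\,\Theta(mz),
\end{equation}
with a unimodular factor independent of $m$.

Fix $m_0\in\mathscr M'$. By the Chinese remainder theorem, the group $\Gamma^*=\{\gamma_{m_0}:\gamma\in\Gamma\}$ has index $12\prod_{p\mid W}2(p+1)=Y^{1+o(1)}$ in $\mathrm{SL}_2(\mathbb Z)$. Divide the part of the standard fundamental domain with imaginary part at most $T$ into $O(T^5)$ cells of hyperbolic diameter at most $T^{-2}/10$. For each $z$ under consideration, choose a coset $\Gamma^*\rho$ and a cell $\mathscr C$ with $m_0z\in\Gamma^*\rho\mathscr C$, and classify $z$ according to this pair.

If $z$ and $z'$ are in the same class, then for some $\gamma\in\Gamma$ the points $m_0z$ and $m_0(\gamma z')$ are within hyperbolic distance $T^{-2}/10$. Dilations are isometries, so the same is true of $w=mz$ and $w'=m(\gamma z')$ for every $m\in\mathscr M'$. On the Euclidean disc with centre $w$ and radius $\frac12\mathrm{Im}\,w$ the height is $O(T)$, and so \eqref{6.2} shows that $\vartheta\ll(T/\mathrm{Im}\,w)^{1/4}$ there. By Cauchy's estimate for the derivative, $\Theta(w)-\Theta(w')\ll T^{1/4}T^{-2}$. The lemma now follows from \eqref{6.3}.
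\end{proof}

We shall apply this to the points
$$z_h=6\alpha h+i/(2W_0P^2)\qquad(1\le h\le Z).$$
Their heights must be controlled without losing a factor $P^\eps$.

\begin{lemma}\label{lem6.2}
There is an absolute constant $A$ such that, for $m\in\mathscr M'$ and $T\ge1$,
$$\sum_{\substack{1\le h\le Z\\ \hgt(mz_h)>T}}\hgt(mz_h)^{1/4}\ll Z(\log P)^AT^{-1/60}.$$
\end{lemma}

\begin{proof}
Let $N(T)$ be the number of terms in the sum. Note that $1/(4P^2)<\mathrm{Im}(mz_h)\le1/(2P^2)$. If $\hgt(mz_h)>T$, then there are coprime integers $r\ge0$ and $b$ with $|rmz_h-b|^2<\mathrm{Im}(mz_h)/T$. Hence
\begin{equation}\label{6.4}
1\le r\le2PT^{-1/2}\quad\text{and}\quad\|6\alpha mhr\|\le P^{-1}T^{-1/2}.
\end{equation}
For $T\ge P^{5/4}$, this gives $6mhr\le6P^{11/8}\log P\le q/2$ and $\|6\alpha mhr\|\le P^{-13/8}$, contrary to \eqref{2.1}. So $N(T)=0$ in this range.

Next suppose that $T\le P^{1/3}$, and put $V=2ZPT^{-1/2}\le P^2$ and $\Delta=P^{-1}T^{-1/2}$. By \eqref{6.4}, we may bound $N(T)$ by the sum of $\tau(v)$ over those $v\le V$ with $\|6\alpha mv\|\le\Delta$. Landreau \cite{Lan} showed that, for some absolute constant $A_0$,
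$$\tau(v)\ll\sum_{\substack{d\mid v\\d\le v^{1/100}}}\tau(d)^{A_0}.$$
Consequently
$$N(T)\ll\sum_{d\le P^{1/50}}\tau(d)^{A_0}\card\{1\le v\le V/d:\|6\alpha mdv\|\le\Delta\}.$$
For each $d$, choose coprime integers $a',q'$ with $1\le q'\le P^{7/4}$ and $|6\alpha mdq'-a'|\le P^{-7/4}$. By \eqref{2.1} we have $6mdq'>q/2$, and so $q'\ge P^{5/4}$. Thus $1/\Delta\le q'\le V/d$. On applying \eqref{2.2} to $6\alpha md$, we see that the last cardinality is $O(V\Delta/d)$. Hence $N(T)\ll Z(\log P)^A/T$ for a suitable $A$.

For $P^{1/3}<T<P^{5/4}$ we use $N(T)\le N(P^{1/3})$. In all cases, therefore, we have $N(T)\ll Z(\log P)^AT^{-4/15}$, and a dyadic summation completes the proof.
\end{proof}

\section{The proof of Theorem \ref{thm1.1}}
We return to the notation of \S\S3 and 4. For $1\le j<P$, let
$$S_j=\sum_{1\le x\le P-j}e(\varphi(x+j)-\varphi(x)).$$
One Weyl differencing step and Cauchy's inequality give
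$$|S(\varphi)|^4\ll P^2+P\sum_{1\le j<P}|S_j|^2.$$
The argument of $S_j$ is a cubic $\psi$ with leading coefficient $4\alpha j$. We apply Lemma \ref{lem2.1} with $N=P$, $H=P/(2M)$ and $m=p$, for each $p\in\mathscr P$. The number $\beta$ does not depend on $p$. Thus the term of $D$ indexed by $h$ has the shape
$$e^{-\pi h^2/H^2}\Psi(24\alpha hjp,p\theta')e(\gamma p^3+\gamma'p),$$
with $\theta',\gamma,\gamma'$ independent of $p$. We average over $p$, and then apply the triangle inequality to the sum over $h$. Since $|\mathscr P|\gg M/\log P$, this yields
$$|S_j|^2\ll P^{1+\eps}M+P^\eps\sum_{1\le h\le H\log P}U(24\alpha hj).$$
Each $n\le X$ has $O(P^\eps)$ representations as $24hj$. By Theorem \ref{thm4.4}, therefore,
\begin{align*}
|S(\varphi)|^4&\ll P^{3+\eps}M+P^{1+\eps}\sum_{1\le n\le X}U(\alpha n)\\
&\ll P^{7/2+\eps}(M^{-7}E)^{1/28}.
\end{align*}
Finally, it follows from \eqref{3.1} that
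$$M^{-7}E\ll P^\eps\bigl(P^{-7/16}+P^{3/2}q^{-1}+qP^{-5/2}\bigr),$$
and Theorem \ref{thm1.1} follows on taking fourth roots.

\section{The proof of Theorem \ref{thm1.2}}
We use the notation of \S\S5 and 6, and denote the sum in the theorem by $S$. For each $m\in\mathscr M'$, apply Lemma \ref{lem2.1} with $\psi(x)=\alpha x^3+\gamma x$, $H=P/(2W)$ and $N=P(W_0/m)^{1/2}$. With this choice of $N$, there is a real number $\beta_m$ for which
$$D=\sum_{h\in\mathbb Z}e^{-\pi h^2/H^2}e(2\alpha m^3h^3+\beta_mh)\vartheta(mz_h),$$
the definition of $z_h$ being extended to all integers $h$. Now $D\ge0$, and $\mathrm{Im}(mz_h)\asymp P^{-2}$ is independent of $h$. We may therefore replace $\vartheta$ by $P^{1/2}\Theta$ at the cost of a bounded factor. Averaging over $m\in\mathscr M'$, we obtain
\begin{equation}\label{8.1}
|S|^2\ll P^{3/2}H^{-1}(\log P)^3\Bigl(P^{1/2}+\sum_{1\le h\le Z}|\Xi(h)|\Bigr),
\end{equation}
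where
$$\Xi(h)=|\mathscr M|^{-1}\sum_{m\in\mathscr M'}\Theta(mz_h)e(2\alpha m^3h^3+\beta_mh).$$

Put $T=Y^{1/1000}$ and $K=e^{\kappa/40}$, and note that $K=Y^{o(1)}$. Consider first those $h$ with $\hgt(mz_h)>T$ for some $m\in\mathscr M'$. By \eqref{6.2}, one has $\Xi(h)\ll\max_m\hgt(mz_h)^{1/4}$. Lemma \ref{lem6.2} and \eqref{5.2} then show that the sum of $|\Xi(h)|$ over these $h$ is
$$\ll|\mathscr M|Z(\log P)^AT^{-1/60}\ll Z/K.$$

By Lemma \ref{lem6.1}, the remaining $h$ fall into at most $Y^{101/100}$ classes, according to the class of $z_h$. Fix a class and a member $h_0$ of it. Put $c_m=\Theta(mz_{h_0})/K$ when $m\in\mathscr M'$ and $|\Theta(mz_{h_0})|\le K$, and put $c_m=0$ otherwise. Let $C(h)$ be the corresponding sum in Lemma \ref{lem5.2}, with $\beta_m=0$ for $m\notin\mathscr M'$. If $h$ is in our class and $|\Theta(mz_{h_0})|>K$, then $|\Theta(mz_h)|>K/2$, and so \eqref{6.2} implies that $\hgt(mz_h)>K^3$. For all $h$ in the class we thus have
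$$\Xi(h)\ll K|C(h)|+T^{-1}+|\mathscr M|^{-1}\sum_{\substack{m\in\mathscr M'\\ \hgt(mz_h)>K^3}}\hgt(mz_h)^{1/4}.$$

By Lemma \ref{lem5.2}, one has $K|C(h)|\le2/K$ with $O(ZY^{-21/20})$ exceptions in each class. There are $O(ZY^{-1/25})$ exceptions in all, and for these we use $|C(h)|\le1$. The last term is summed over all $h$ by means of Lemma \ref{lem6.2}. Altogether,
\begin{align*}
\sum_{1\le h\le Z}|\Xi(h)|&\ll Z\bigl(K^{-1}+KY^{-1/25}+T^{-1}+(\log P)^AK^{-1/20}\bigr)\\
&\ll Z(\log P)^Ae^{-\kappa/800}.
\end{align*}
It now follows from \eqref{8.1} that $|S|^2\ll P^{3/2}(\log P)^{A+4}e^{-\kappa/800}$. Since $\kappa\gg(\log P)^{11/20}$, this proves Theorem \ref{thm1.2}.

\section{The proofs of Theorems \ref{thm1.3} and \ref{thm1.4}}
Let $k$ be $3$ or $4$, and put
\begin{align*}
Q_3&=P^{7/5},&\mathscr E_3&=P^{3/4}\exp\bigl(-\sqrt{\log P}\bigr),\\
Q_4&=P^{7/4-1/228},&\mathscr E_4&=P^{7/8-1/456+\eps}.
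\end{align*}
Given a real number $\alpha$, choose coprime integers $b,r$ with $1\le r\le P^k/Q_k$ and $|r\alpha-b|\le Q_kP^{-k}$. Write $\Lambda=r+P^k|r\alpha-b|$. We claim that
\begin{equation}\label{9.1}
f_k(\alpha)\ll P\Lambda^{-1/k}+\mathscr E_k.
\end{equation}
By \cite[Theorems 4.1, 4.2 and 7.3]{hlm}, one has $f_k(\alpha)\ll P\Lambda^{-1/k}+\Lambda^{1/2+\eps}$. When $r\le Q_k$ we have $\Lambda\le2Q_k$, and \eqref{9.1} follows. When $r>Q_k$, we apply Theorem \ref{thm1.1} or \ref{thm1.2} with the approximation $b/r$. This gives $f_k(\alpha)\ll\mathscr E_k$, since in the quartic case $(P^{3/2}/Q_4)^{1/112}=P^{-1/456}$.

Now suppose that \eqref{1.1} holds. If $a/q=b/r$, then $\Lambda\ge q$. Otherwise
$$1\le|ar-bq|\le r|q\alpha-a|+q|r\alpha-b|\le\Lambda(q^{-1}+qP^{-k}).$$
In either case $\Lambda^{-1}\le q^{-1}+qP^{-k}$, and Theorem \ref{thm1.3} follows from \eqref{9.1}.

For Theorem \ref{thm1.4}, let $\eps$ be small and put $N=\lfloor P^{1/8+1/456-2\eps}\rfloor$. Suppose that $\|\alpha x^4\|\ge1/N$ for $1\le x\le P$. By \cite[Theorem 2.2]{Bak}, this implies that $\sum_{1\le l\le N}|f_4(l\alpha)|\gg P$, and so $|f_4(l\alpha)|\gg P/N$ for some $l\le N$. We apply \eqref{9.1} to $l\alpha$. As $\mathscr E_4=o(P/N)$, there are integers $b$ and $r\ge1$ with $r+P^4|rl\alpha-b|\ll N^4$. The integer $x=rl$ satisfies $x\ll N^5=o(P)$ and
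$$\|\alpha x^4\|\le x^3|rl\alpha-b|\ll N^{19}P^{-4}=o(1/N).$$
For large $P$ this is a contradiction, and Theorem \ref{thm1.4} is proved.
\medskip

We end with two remarks on the limits of the method. First, the mean value estimates used in \cite{BW} are governed by the set on which $|f_4(\alpha)|$ is near $P^{5/6}$. Theorem \ref{thm1.3} does not reach this level, and so it does not reduce the number of variables required there. Second, the proof of Theorem \ref{thm1.1} saves a power in most of the cubic sums $S_j$, but not in any prescribed one. A single cubic sum supplies only about $P$ of the roughly $P^2$ fractions $b/r$. To save a power by this route, one would have to show that $F(r,b)$ is large for at most $P^{1-\delta}$ fractions, for some $\delta>0$, and the argument of \S3 falls short of this. The argument of \S8 cannot save a power either, because $W$ has only $P^{o(1)}$ divisors. Whether the exponent $3/4$ can be lowered for all minor arc $\alpha$ remains open.

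\begin{thebibliography}{99}
\bibitem{Bak} R. C. Baker, \emph{Diophantine inequalities}, Oxford University Press, 1986.
\bibitem{Bak16} R. C. Baker, \emph{Small fractional parts of polynomials}, arXiv:1602.04245.
\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{13} (1986), 449--472.
\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.
\bibitem{BW} J. Br\"udern and T. D. Wooley, \emph{Pairs of diagonal quartic forms: the asymptotic formulae}, arXiv preprint, November 2022.
\bibitem{Dan} I. Danicic, \emph{Contributions to number theory}, Ph.D. thesis, University of London, 1957.
\bibitem{FG} D. Flores Galiote, \emph{Bounds for the binary quartic Weyl sum}, arXiv:2611.03583.
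\bibitem{HB3} D. R. Heath-Brown, \emph{Bounds for the cubic Weyl sum}, J. Math. Sci. \textbf{171} (2010), 813--823.
\bibitem{HB4} D. R. Heath-Brown, \emph{Bounds for the quartic Weyl sum}, arXiv:2312.14531.
\bibitem{Hu} X. Hu, \emph{Improved Weyl bounds on short intervals}, arXiv:2609.02478.
\bibitem{Kar} A. A. Karatsuba, \emph{Fractional parts of functions of a special form}, Izv. Math. \textbf{59} (1995), 721--740.
\bibitem{Kerr} B. Kerr, \emph{On the cubic Weyl sum}, arXiv:2101.08058.
\bibitem{Lan} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.
\bibitem{MS} J. Marklof and A. Str\"ombergsson, \emph{Equidistribution of Kronecker sequences along closed horocycles}, Geom. Funct. Anal. \textbf{13} (2003), 1239--1280.
\bibitem{PC} \emph{Pair correlation of quadratic sequences at the mean spacing}, preprint, arXiv:2612.42214.
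\bibitem{Rud} D. J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 395--406.
\bibitem{Shi} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. (2) \textbf{97} (1973), 440--481.
\bibitem{V86} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.
\bibitem{hlm} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd edition, Cambridge University Press, 1997.
\bibitem{Weyl} H. Weyl, \emph{\"Uber die Gleichverteilung von Zahlen mod. Eins}, Math. Ann. \textbf{77} (1916), 313--352.
\bibitem{Woo15} T. D. Wooley, \emph{Mean value estimates for odd cubic Weyl sums}, Bull. London Math. Soc. \textbf{47} (2015), 946--957.
\bibitem{Woo19} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.
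\end{thebibliography}
\end{document}
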